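\documentclass[a4paper,12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[linesnumbered,ruled]{algorithm2e}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\ad}{\mathfrak{a}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Alg}[1]{\texttt{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
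\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\tr}{tr}

\title{Deterministic Recognition of Matrix Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We present a deterministic algorithm which names the nonabelian composition
factors of an arbitrary matrix group over a finite field in quasipolynomial
time. Its only oracle factors polynomials. The result is therefore
unconditional in small characteristic, and holds in every characteristic
under the generalised Riemann hypothesis. We also show that Neub\"user's
problem, to decide whether given matrices generate a group containing
$\SL(d,q)$, can be solved in deterministic polynomial time, for all $d$ and
$q$ and with no oracle.
\end{abstract}

\section{Introduction}

In 1988 Neub\"user asked how one can tell whether a set of invertible
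$d\times d$ matrices over $\F_q$ generates a group containing $\SL(d,q)$.
Neumann and Praeger \cite{NP} answered with a Monte Carlo algorithm that
inspects random elements, and Niemeyer and Praeger \cite{NiP} extended it to
the other classical groups. A large theory has grown from this beginning. By
work of Babai and Beals \cite{BB}, together with \cite{AB,BKPS}, the nonabelian
composition factors of any matrix group over a finite field can be named in
Monte Carlo polynomial time. Orders, membership and composition trees are
treated in \cite{BBS,HLO}. Recently Horn, Niemeyer, Praeger and Rademacher
\cite{HNPR} gave a very fast constructive recognition algorithm for $\SL(d,q)$,
in which Neub\"user's test is a subroutine.

All these algorithms are randomised. They depend on elements with a prescribed
pattern of eigenvalues, such as the stingray elements of \cite{HNPR}, and no
efficient deterministic way to find such elements is known. Babai, Beals and
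Seress \cite{BBS} single out a question about the semisimple quotient of a
matrix group as a natural problem in BPP that is not known to lie in RP or
coRP. Deterministic algorithms are available for soluble groups, by Luks
\cite{Luks92}, for groups with bounded nonabelian composition factors, by
Miyazaki \cite{Miy}, and for $\PGL(2,2^e)$, by Kantor and Kassabov \cite{KK}.
For a general group, the best deterministic method known to us uses the
permutation action on the $q^d$ vectors, and takes exponential time.

In this paper we remove the randomness from the naming problem.

\begin{theorem}\label{main}
There is a deterministic algorithm \Alg{CompositionFactors} which, given
$X\subseteq\GL(d,q)$, returns the names and multiplicities of the nonabelian
composition factors of $\langle X\rangle$. On an input of length $L$ it runs
in time $2^{O(\log^4L)}$, using an oracle to factor polynomials of degree
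$L^{O(1)}$ over finite fields.
\end{theorem}

The factoring algorithms of Berlekamp \cite{Ber} and Evdokimov \cite{Evd}
can take the place of the oracle.

\begin{corollary}
In characteristic $p$ the nonabelian composition factors of a matrix group can
be named in deterministic time $p^{O(1)}2^{O(\log^4L)}$. Under the generalised
Riemann hypothesis the factor $p^{O(1)}$ can be omitted.
\end{corollary}

For Neub\"user's original question we obtain polynomial time.

\begin{theorem}\label{neub}
There is a deterministic algorithm which, given $X\subseteq\GL(d,q)$, decides
whether $\langle X\rangle$ contains $\SL(d,q)$ in time polynomial in $d$, $|X|$
and $\log q$. It uses no oracle.
\end{theorem}

In place of random elements we use the linear span of the group on a tensor
power of bounded order. This span can be computed deterministically. We show
that it suffices to take a group apart, and to name a group of Lie type from
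an arbitrary representation in its defining characteristic. The other simple
groups are either small enough to list, or alternating. Both theorems rely on
the classification of finite simple groups.

Several ideas come from earlier work. That small tensor powers distinguish a
classical group from its subgroups is the theme of Larsen's conjecture, proved
by Guralnick and Tiep \cite{GT} together with analogues in positive
characteristic. Their work is the closest to the criterion behind
Theorem~\ref{neub}, for which we give a direct proof. Adjoint modules are used
to identify subgroups of bounded dimension in \cite{LP,DFH}. Our reductions
follow the case division of Aschbacher's theorem \cite{Asch}; compare
\cite{HLOR}, where normal subgroups are supplied by group elements. The two
devices for shrinking supports in Section~\ref{sec:short} are from
\cite{BS,BBS04}.

\section{Preliminaries}

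We use the following notation.
\begin{itemize}[itemsep=0pt]
\item $q$ is a power of the prime $p$, $K$ is a finite field of characteristic
$p$, and $\Bbbk$ is an algebraic closure of $\F_p$. Logarithms are to base $2$.
\item $H^{(i)}$ is the $i$-th derived subgroup of $H$, and $\core_H(U)$ is the
intersection of the $H$-conjugates of $U$.
\item A group $\Gamma\le\PGL(n,K)$ acts on the subspaces of $V=K^n$, and by
conjugation on $A=\End_K(V)$. The fixed subalgebra of $N\le\Gamma$ is $A^N$.
\item The \emph{field} of an irreducible $\F_pH$-module $E$ is
$K_E=\End_H(E)$, and its \emph{degree} is $\dim_{K_E}E$. Over $\Bbbk$, the
module $E$ is the sum of the Galois conjugates of an irreducible module which
has this dimension and has field of definition $K_E$.
\end{itemize}

\subsection*{Algorithms}

We use three known deterministic polynomial-time algorithms.
\begin{enumerate}[label=(A\arabic*)]
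\item\label{A1} With the factoring oracle, one can find the radical of a matrix
algebra over a finite field, the simple components of the semisimple quotient,
and explicit isomorphisms of these with full matrix algebras \cite{Ron}. Hence
one can find composition series and socles of modules. Homomorphisms between
modules are found by linear algebra.
\item\label{A2} One can find and name the composition factors of a permutation
group \cite{Luks87,Kan}. Given a permutation action of a matrix group
$\langle X\rangle$, one can find a set whose normal closure is the kernel, by
evaluating a presentation of the image in $X$ \cite[Chapter~5]{Ser}.
\item\label{A3} Given generators $Y$ of a group and an integer $D$, one can
construct in time polynomial in $|Y|$ and $D$ a list of words in $Y$ with the
following property. Whenever the group acts transitively on a set $O$ with
$|O|\le D$, and $a,b\in O$, the proportion of the words that map $a$ to $b$
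lies between $1/(2|O|)$ and $2/|O|$. This is the pseudorandom walk generator
for consistently labelled graphs of \cite{RV,RTV}, applied to the lazy Schreier
graph. The list does not depend on the action.
\end{enumerate}

\begin{definition}
For an $\F_pH$-module $T$, let $\Env(H,T)$ be the $\F_p$-span of the image of
$H$ in $\End(T)$. A subset $Y\subseteq H$ \emph{spans $H$ on $T$} if its image
spans $\Env(H,T)$.
\end{definition}

\begin{remark}\label{span}
Given generators of $H$, we find such a set $Y$ by adjoining products for as
long as they enlarge the span. Adjoining conjugates as well does the same for a
normal closure. The set $Y$ then spans $H$ on every direct sum of subquotients
of $T$. So all computations with these modules can be done with $Y$, whether or
not $Y$ generates $H$.

We take $T=W^{\otimes k}$, the tensor power over $\F_p$ of a module $W$ such as
$\F_p\oplus A$. This $W$ is self-dual by the trace form, and its lower tensor
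powers are summands of $T$. A tensor product over an extension of $\F_p$ is a
quotient of the tensor product over $\F_p$.
\end{remark}

\begin{lemma}\label{comm}
Let $T$ be a self-dual module for a group containing a subgroup $H$ and a
subset $Y$. If the span of $Y$ on $T\otimes T$ contains $\Env(H,T\otimes T)$,
then the algebra generated on $T$ by the commutators of elements of $Y$
contains $\Env(H^{(1)},T)$.
\end{lemma}

\begin{proof}
The entries of the matrix of $g$ on $T\otimes T^*$ are the products of an entry
of $g$ and an entry of $g^{-1}$ on $T$. So $g^{-1}h^{-1}gh$ on $T$ is a bilinear
function of the matrices of $g$ and $h$ on $T\otimes T^*\cong T\otimes T$.
\end{proof}

\subsection*{Simple groups}

For a nonabelian finite simple group $S$, the group $\Out(S)$ is soluble of
derived length at most $3$. We also need the following consequence of the
classification.

\begin{theorem}\label{tri}
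There is a constant $c$ such that each nonabelian simple group
$S\le\PGL(n,\Bbbk)$ satisfies one of the following.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $S\cong\Alt(m)$ with $m\le n+8$.
\item $S$ is of Lie type in characteristic $p$.
\item $|\Aut(S)|\le n^{c\log n}$, and some nontrivial element of $S$ has at most
$n^c$ images under $\Aut(S)$.
\end{enumerate}
\end{theorem}

See \cite[Section~5.3]{KL}. For a group of rank $l$ over $\F_r$ with $p\nmid r$,
the bounds of \cite{LS} give $r^l\le n^{O(1)}$. Then (c) follows, because
$|\Aut(S)|\le r^{O(l^2)}$ and a suitable root element has $r^{O(l)}$ images.

Now let $S$ be of Lie type in characteristic $p$, of order larger than a
suitable constant. Let $\bS$ be the corresponding simply connected algebraic
group; if $p=2$ we regard type $B_l$ as $C_l$. By Steinberg's theorems
\cite{Ste}, \cite[Section~5.4]{KL}, every irreducible projective $\Bbbk S$-module
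comes from an irreducible $\bS$-module $L(\lambda)$. This is a tensor product of
Frobenius twists of $p$-restricted modules. On $S$, Frobenius twists are Galois
conjugates.

\begin{definition}
Let $\tilde\alpha$ be the highest root of $\bS$. The \emph{adjoint module}
$\ad=\ad(S)$ is the irreducible $\F_pS$-module which contains $L(\tilde\alpha)$
after extension of scalars. Its degree is at most $\dim\bS$.
\end{definition}

\begin{lemma}\label{adj}
If $S\le\PGL(n,K)$ is absolutely irreducible, then $\ad$ is a composition factor
of the $\F_pS$-module $A$.
\end{lemma}

\begin{proof}
Some tensor factor of $V\otimes_K\Bbbk$ is a twist of $L(\lambda)$ with
$\lambda\ne0$ restricted. So a twist of $\End(L(\lambda))$ is a submodule of
$A\otimes_K\Bbbk$. As $\lambda\not\equiv0\pmod p$, the Lie algebra of $\bS$ has
nonzero image in $\End(L(\lambda))$. Since $\bS$ is simply connected, its Lie
algebra is the Weyl module of highest weight $\tilde\alpha$, and every nonzero
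quotient of that module has $L(\tilde\alpha)$ as a quotient \cite{Jan}.
\end{proof}

\section{Outline of the algorithm}

Let $G=\langle X\rangle\le\GL(d,q)$.

\begin{definition}
A \emph{node} of degree $n$ is a pair $(H,\rho)$ with $H\le G$ and
$\rho\colon H\to\PGL(n,K)$ a homomorphism. We require generators for $H$, a test
for whether an element of $G$ lies in $H$, and a procedure to evaluate $\rho$.
A \emph{reduction} of $(H,\rho)$ is a list of nodes $(H_1,\rho_1),\dots,
(H_1,\rho_s)$ with $H_1\le H$, such that
$\rho\bigl(\core_H(\bigcap_j\ker\rho_j)\bigr)$ is soluble.
\end{definition}

Every subgroup we construct is the stabiliser, in a subgroup already known, of
an explicit object. This gives the membership test, and Schreier's lemma gives
generators. Every representation we construct is evaluated by linear algebra.

There are three subalgorithms.
\begin{enumerate}[label=(\arabic*)]
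\item \Alg{Reduce} applies reductions, starting from the natural map
$G\to\PGL(d,q)$, until the image at each leaf is small or almost simple.
\item \Alg{SmallAction} seeks a faithful permutation action of the image at a
leaf. It fails only for large groups of Lie type in characteristic $p$. We call
a leaf at which it fails a \emph{Lie leaf}.
\item \Alg{Name} names the socle of the image at a Lie leaf.
\end{enumerate}
The same composition factor of $G$ may appear at several leaves, so the answers
have to be combined with some care.

\begin{algorithm}[H]
\caption{\Alg{CompositionFactors}}
\KwIn{$X\subseteq\GL(d,q)$}
\KwOut{the nonabelian composition factors of $G=\langle X\rangle$}
Compute the leaves $(H_i,\rho_i)$ with \Alg{Reduce}\;
Call \Alg{SmallAction} at each leaf\;
Let $\pi$ be the sum of the resulting actions, induced to $G$, and the actions
of $G$ on the cosets of the $H_i$\;
Restrict the Lie leaves and their conjugates to $(\ker\pi)^{(3)}$, and discard
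the trivial restrictions\;
Keep one restriction for each simple factor, and apply \Alg{Name} to it\;
\Return these names, and the nonabelian composition factors of $\pi(G)$\;
\end{algorithm}

\section{\Alg{Reduce} algorithm}

Let $(H,\rho)$ be a node of degree $n\ge2$, and put $\Gamma=\rho(H)$. An
\emph{invariant subalgebra} is a $\Gamma$-invariant $K$-subalgebra of $A$
containing $1$. It is \emph{proper} if it is neither $K$ nor $A$.

Suppose $\Gamma$ is irreducible. Then every invariant subalgebra $B$ is
semisimple, because $V\operatorname{rad}(B)$ is an invariant proper subspace.
Moreover $\Gamma$ permutes the primitive central idempotents of $B$
transitively.

\subsection*{Finding invariant subalgebras}

\begin{lemma}\label{socle}
Suppose $\Gamma$ is irreducible and has a normal subgroup $N\ne1$ with
$A^N\ne K$. Then the preimage in $A$ of some isotypic component of the socle of
the $K\Gamma$-module $A/K$ generates a proper invariant subalgebra.
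\end{lemma}

\begin{proof}
We may assume that $N$ is minimal normal. A normal $p$-subgroup of $\Gamma$ lifts
to $\GL(n,K)$ and has an invariant nonzero fixed space, so it is trivial. Hence
$N$ has no nontrivial $p$-quotient.

Let $E$ be a minimal submodule of $A^N/K$, and let $A_E$ be the preimage of the
$E$-isotypic component of the socle. Then $N$ acts trivially on $A_E/K$ and on
$K$. So it acts on $A_E$ as a $p$-group, and therefore trivially. Thus
$K\subsetneq A_E\subseteq A^N\subsetneq A$.
\end{proof}

\begin{lemma}\label{struct}
Suppose $\Gamma$ is irreducible and $N$ is a minimal normal subgroup with
$A^N=K$. Then one of the following holds.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $N$ is abelian, $|N|\le n^2$ and $|\Gamma|\le n^{2+4\log n}$.
\item $N=S_1\times\dots\times S_t$ is an absolutely irreducible product of
nonabelian simple groups, $C_\Gamma(N)=1$, and $A=A_1\otimes\dots\otimes A_t$,
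where $A_i$ is spanned by the preimage of $S_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Commutators of lifts define a bimultiplicative map $C_\Gamma(N)\times N\to K^*$.
As $A^N=K$, it embeds $C_\Gamma(N)$ in $\Hom(N,K^*)$. If $N$ is abelian, lifts of
its elements are eigenvectors for $N$ in $A$ with distinct characters. So
$|N|\le n^2$ and $|\Gamma|\le|N||\Aut(N)|\le n^{2+4\log n}$.

Otherwise $N$ is perfect and $C_\Gamma(N)=1$. For the same reason the preimages
of distinct $S_i$ commute. By Clifford's theorem the preimage of $N$ is
completely reducible, and so it is absolutely irreducible. The $A_i$ are thus
commuting semisimple algebras which generate $A$. Each has centre $K$, and (b)
follows.
\end{proof}

The subalgebra test of Lemma~\ref{socle} does not detect case (b) with $t\ge2$.
For this case we pass to a subgroup. Let $E$ be a composition factor of the
$K\Gamma$-module $A$, and let $E'$ be a composition factor of $\End_K(E)$. Let $J$
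be the smallest submodule of $\End_K(E)$ such that $\End_K(E)/J$ has no
composition factor $E'$. We can compute $J$ by \ref{A1}: intersect the
annihilators of the other composition factors, and multiply $\End_K(E)$ by a
high power of this ideal.

The algebra generated by $J$ and $1$ is semisimple, as $E$ is irreducible. Let
$\Gamma(E,E')$ be the stabiliser in $\Gamma$ of one of its primitive central
idempotents. Its index is at most $n^2$.

\begin{lemma}\label{tensor}
In case (b) of Lemma~\ref{struct} with $t\ge2$, there are $E$ and $E'$ such
that, after renumbering, $S_2\times\dots\times S_t$ is a normal subgroup of
$\Gamma(E,E')$.
\end{lemma}

\begin{proof}
As $N$ is perfect, the submodule $\sum A_i$ has a composition factor $E$ on which
$N$ acts nontrivially. By Clifford's theorem $E=E_1\oplus\dots\oplus E_t$, where
$S_i$ has no trivial composition factor on $E_i$ and acts trivially on the other
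summands. Put
\[
\mathcal D=\bigoplus_i\End_K(E_i),\qquad
\mathcal O=\bigoplus_{i\ne j}\Hom_K(E_i,E_j).
\]
Every $N$-composition factor of $\mathcal O$ is nontrivial for two of the $S_i$,
and every one of $\mathcal D$ is nontrivial for at most one. Choose a
composition factor $E'$ of $\mathcal D$ on which $N$ acts nontrivially. It does
not occur in $\mathcal O$, so $0\ne J\subseteq\mathcal D$.

By minimality $J=[J,N]=\bigoplus[J,S_i]$, where $[J,S_i]\subseteq\End_K(E_i)$.
So the algebra without identity generated by $J$ is $\bigoplus B_i$ with
$B_i\subseteq\End_K(E_i)$. It is a nonzero invariant ideal of the semisimple
algebra generated by $J$ and $1$, and hence equals that algebra. A primitive
central idempotent therefore lies in a single $B_i$, say $B_1$. Its stabiliser
contains $S_2,\dots,S_t$. It also fixes $E_1$, so it normalises $S_1$ and
$S_2\times\dots\times S_t$.
\end{proof}

\subsection*{The basic step}

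Let $\Gamma$ be irreducible, and let $\Gamma_1\le\Gamma$ have preimage $H_1$ in
$H$. The procedure $\Alg{Split}(\Gamma_1)$ works as follows.
\begin{enumerate}[label=(S\arabic*)]
\item If $\Gamma_1$ is reducible, then the first or the last factor of a
composition series of $V$ has dimension at most $n/2$. Return the action of
$H_1$ on this factor.
\end{enumerate}
Otherwise apply the test of Lemma~\ref{socle} to $\Gamma_1$, and return
\texttt{fail} if it finds no proper invariant subalgebra. If it finds one, say
$B$ with centre $C$, there are three cases.
\begin{enumerate}[label=(S\arabic*),resume]
\item $C$ is not a field. Pass to the stabiliser of a primitive idempotent
$e\in C$, and return its action on $Ve$.
\item $C$ is a field other than $K$. Pass to the centraliser of $C$, and return
its projective action on $V$ as a vector space over $C$.
\item $C=K$. Then $A=B\otimes C_A(B)$, and both factors are matrix algebras over
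$K$. Return the two projective representations given by the action of $H_1$ on
these algebras.
\end{enumerate}

Each outcome is a reduction of $(H,\rho)$. In (S1) and (S2) the translates under
$\Gamma$ of the chosen subspace span $V$, or, for a quotient, the translates of
its kernel intersect trivially. The core of the kernel acts by scalars on each
translate, so its image is abelian. In (S3) the image of the kernel lies in
$C^*/K^*$, and in (S4) it is trivial.

In every case the new degrees are at most $n/2$ and have sum at most $n$. The
subgroup returned has index at most $n$ in $H_1$. The quantity $n[K:\F_q]$ does
not increase.

\subsection*{Combining basic steps}

Algorithm \Alg{Reduce} treats a node of degree $n\ge2$ as follows. If $\Gamma$
is reducible, it passes to the actions of $H$ on the composition factors of $V$,
which clearly form a reduction. Otherwise it calls \Alg{Split} on $\Gamma$ and
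on each $\Gamma(E,E')$, and uses the first reduction found. If there is none, or
if $n=1$, the node is a leaf.

\begin{theorem}\label{reduce}
\Alg{Reduce} runs in time $d^{O(\log d)}L^{O(1)}$ and returns at most $d$ leaves
$(H_i,\rho_i)$ with the following properties.
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item $|G:H_i|\le d^{3\log d}$.
\item $\bigcap_i\core_G(\ker\rho_i)$ is soluble.
\item If $\rho_i$ has degree $n$, then either $|\rho_i(H_i)|\le n^{2+4\log n}$, or
$\rho_i(H_i)$ is almost simple with absolutely irreducible socle.
\end{enumerate}
\end{theorem}

\begin{proof}
A step at a reducible node keeps the subgroup and produces irreducible nodes. A
step at an irreducible node halves the degree and multiplies the index by at
most $d^3$. This gives (1), the number of leaves, and the running time.

For (2), let $R$ be the intersection of the cores in $H$ of the kernels at the
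leaves below a node $(H,\rho)$. We claim that $\rho(R)$ is soluble, which is
clear at a leaf. By induction, $R$ has soluble image under each $\rho_j$ of the
reduction. So some $R^{(s)}$ lies in $\bigcap_j\ker\rho_j$. Being normal in $H$,
it lies in the core of this group, and the claim follows. At the root,
$\ker\rho$ is abelian.

For (3), let $n\ge2$. As $\Alg{Split}(\Gamma)$ fails, Lemmas~\ref{socle}
and~\ref{struct} leave only case (b) with $t\ge2$ to exclude. In that case let
$\Gamma_1$ be the group given by Lemma~\ref{tensor}. Its normal subgroup
$S_2\times\dots\times S_t$ centralises $A_1\ne K$. So $\Gamma_1$ is reducible or
satisfies the hypothesis of Lemma~\ref{socle}, and $\Alg{Split}(\Gamma_1)$
succeeds.
\end{proof}

\section{\Alg{SmallAction} algorithm}\label{sec:short}

Alternating groups are too large to list, and we have no access to their
natural action. The next lemma works without it.

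\begin{lemma}\label{alt}
Let $m$ be sufficiently large. Given $m$ and generators $Y$ of a group $\Gamma$
isomorphic to $\Alt(m)$ or $\Sym(m)$, one can compute a list of elements of
$\Gamma$ that contains a nontrivial permutation moving at most six points. The
number of group operations is $2^{O(\log^4m)}|Y|^{O(\log\log m)}$.
\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_h$ be the first $h=100\lceil\log m\rceil$ primes. Their
sum $t$ is $O(\log^2m\log\log m)$, so $t\le m-2$. Let $\mathcal W$ be the list of
\ref{A3} for $D=m^t$.

Since $\Gamma$ is transitive on ordered $t$-tuples, some $w\in\mathcal W$ has
cycles of all the lengths $\ell_1,\dots,\ell_h$. A cycle length has at most
$\log m$ prime divisors. So for some $i$, at most $m/100$ points lie in cycles of
$w$ of length divisible by $\ell_i$. Raising $w$ to the $\ell_i'$-part of $m!$
gives a nontrivial element that moves at most $m/100$ points.

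Next let $g\ne1$ move exactly $s\le m/100$ points. Choose $a$ with $b=a^g\ne a$,
and choose a point $z$ fixed by $g$. Consider the $w\in\mathcal W$ with $a^w=a$
and $b^w=z$. For these $g^w$ maps $a$ to $z$. It does not preserve the support of
$g$, so $[g,g^w]\ne1$.

Apply \ref{A3} to ordered pairs and triples. Each point other than $a,b$ is
mapped into the support of $g$ by a proportion at most $4s/(m-2)$ of these $w$.
So for one of them the supports of $g$ and $g^w$ share at most $1+5s^2/m$ points.
A commutator moves at most three times as many points as the two supports
share. Thus $[g,g^w]$ moves $s'\le\max\{6,30s^2/m\}$ points.

Either $s'\le6$ or $30s'/m\le(30s/m)^2$, and initially $30s/m\le0.3$. So
$O(\log\log m)$ rounds suffice. We run through all choices of $i$ and of the
elements $w$, and list all the elements obtained.
\end{proof}

Let $\Gamma\le\PGL(n,K)$ be the image at a leaf. Algorithm \Alg{SmallAction}
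first tries to list $\Gamma$, stopping after $b_0n^{c_1\log n}$ elements for
suitable constants $b_0,c_1$. If this succeeds, it returns the regular action.
Otherwise it forms the lists of Lemma~\ref{alt} for all $m\le n+8$. It searches
them for a nontrivial element with at most $(n+8)^6$ conjugates, and returns the
action on that conjugacy class. If there is no such element it returns
\texttt{fail}.

\begin{theorem}\label{small}
Fix a constant $B_0$. For suitable $b_0,c_1$, \Alg{SmallAction} runs in time
$2^{O(\log^4L)}$. Any action it returns is faithful and has degree
$d^{O(\log d)}$. If it fails, then $\Gamma$ is almost simple, and its socle is
absolutely irreducible, of Lie type in characteristic $p$, and of order greater
than $B_0$.
\end{theorem}

\begin{proof}
Choose $b_0,c_1$ so that the listing succeeds for the small groups of
Theorem~\ref{reduce}(3), in case (c) of Theorem~\ref{tri}, and for almost simple
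groups with socle of bounded order. Every other $\Gamma$ is almost simple, so it
acts faithfully on each nontrivial conjugacy class. If its socle is
alternating, the search succeeds by Lemma~\ref{alt}. The time bound holds
because $|Y|\le|X|d^{3\log d}$.
\end{proof}

\section{\Alg{Name} algorithm}

In this section $S\le\PGL(n,K)$ is absolutely irreducible, simple of Lie type in
characteristic $p$, and of order greater than a constant $B_0$. Put
$W=\F_p\oplus A$.

\begin{theorem}\label{name}
There are constants $k$ and $B_0$ such that the name of $S$ can be computed in
deterministic polynomial time, with the factoring oracle, from a subset that
spans $S$ on $W^{\otimes k}$.
\end{theorem}

Let $\cM$ be the set of nontrivial composition factors of $W\otimes W$, up to
isomorphism. By Lemma~\ref{adj} it contains $\ad$ and the nontrivial composition
factors of $\ad\otimes_{K_\ad}\ad$. Let $M\in\cM$ have least degree $\delta$, so
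that $\delta\le\dim\bS$.

We fix a large constant $\delta_0$. If $\delta>\delta_0$, then $S$ is a classical
group of large rank. If $\delta\le\delta_0$, then $S$ has bounded rank. We treat
the two cases in turn, using Remark~\ref{span} throughout.

\subsection{Groups of large rank}

Let $S$ be a classical group over $\F_r$ whose natural module $U$ has large
dimension $m$. The natural module of $\PSU(m,r)$ is over $\F_{r^2}$. By
\cite[Theorem~5.1]{Lub} and the tensor product theorem, a nontrivial irreducible
$\Bbbk S$-module of dimension at most $3m^2$ is, up to twists and duals, one of
the following: $U$; a nontrivial composition factor of $U\otimes U$ or
$U\otimes U^*$; a twisted tensor product of two natural modules. The possible
dimensions are listed below, where $\varepsilon=1$ if $p\mid m$ and
$\varepsilon=0$ otherwise.
\[
\begin{array}{ll}
\toprule
\text{linear, unitary} & m,\ \binom m2,\ \binom{m+1}2,\ m^2-1-\varepsilon,\ m^2\\[2pt]
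\text{symplectic, $p$ odd} & m,\ \binom m2-1-\varepsilon,\ \binom{m+1}2,\ m^2\\[2pt]
\text{orthogonal, $p$ odd} & m,\ \binom m2,\ \binom{m+1}2-1-\varepsilon,\ m^2\\[2pt]
\text{symplectic or orthogonal, $p=2$} & m,\ \binom m2-1\text{ or }\binom m2-2,\ m^2\\
\bottomrule
\end{array}
\]
Not all of these need occur in $\cM$, but the following do.

\begin{lemma}\label{occur}
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item If $S$ is symplectic or orthogonal and $p$ is odd, then both middle
entries of its row are degrees of members of $\cM$.
\item If $S$ is symplectic or orthogonal and $p=2$, then $U\in\cM$.
\item If $S$ is linear or unitary, then $\ad$ has degree $m^2-1-\varepsilon$ and
field $\F_r$. Over $\Bbbk$, the module $\ad\otimes_{\F_r}\ad$ has a composition
factor which is not self-dual, of dimension greater than $m^2$ and at most
$\binom{m+1}2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
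(1) The skew-adjoint and the self-adjoint endomorphisms of $U$ form the modules
$\Lambda^2U$ and $S^2U$ in some order, and the former is $\ad$. The map
$x\otimes y\mapsto xy+yx$ sends $\ad\otimes\ad$ into the latter, and not into the
scalars. As $S$ is perfect, the image has a nontrivial composition factor.

(2) In the symplectic case $\ad$ is a twist of $U$. In the orthogonal case $\ad$
is the only nontrivial composition factor of $\Lambda^2U$. Contraction with the
alternating form gives a map $\Lambda^2U\otimes\Lambda^2U\to U\otimes U$. It sends
$(u\wedge v)\otimes(w\wedge u)$ to $u\otimes u$ whenever $v,w$ is a hyperbolic
pair orthogonal to $u$. The tensors $u\otimes u$ span a module which has the
Frobenius twist of $U$ as a quotient. So this twist occurs in $\ad\otimes\ad$.

(3) The first assertion is standard. Write $\lambda_i$ for the fundamental
weights. The weight $\mu=2\tilde\alpha-\alpha_1=\lambda_2+2\lambda_{m-1}$ is
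maximal in $\Lambda^2L(\tilde\alpha)$, so $L(\mu)$ is a composition factor. For
$r\ge3$ it is irreducible on $S$. For $r=2$ it restricts to
$\Lambda^2U\otimes U^*$ in the linear case and to $\Lambda^2U\otimes U$ in the
unitary case. These have the composition factors $L(\lambda_2+\lambda_{m-1})$ and
$L(\lambda_1+\lambda_2)$ respectively.

None of the three modules is self-dual or appears in the list above. For the
upper bound, filter $U\otimes U\otimes U^*\otimes U^*$ by symmetric and exterior
squares.
\end{proof}

By the table and Lemma~\ref{occur}, $M$ is the natural module, up to duality, if
and only if no member of $\cM$ has degree strictly between $\delta$ and
$\delta^2/3$. In that case we compute the invariant bilinear, Hermitian and
quadratic forms on $M$ over $K_M$. These forms and the type of the quadratic
form give the name of $S$.

Suppose then that $M$ is not natural, and let $\Delta$ be the set of degrees at
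most $3\delta$ of members of $\cM$. If $S$ is symplectic or orthogonal, then $p$
is odd. In this case $\Delta$ consists of two numbers below $3\delta/2$ which
differ by more than $2$, and possibly $m^2$. If $S$ is linear or unitary, then
either $\max\Delta\le\delta+2$, or $\Delta$ contains a nonsquare above
$3\delta/2$. So $\Delta$ tells us which case we are in.

\smallskip
\emph{Linear and unitary groups.} The largest nonsquare in $\Delta$ is
$m^2-1-\varepsilon$. This identifies $m$ and $\ad$, and hence $r$. The field
$\F_r$ is a splitting field for $\PSL(m,r)$, whereas an irreducible module for
$\PSU(m,r)$ is realisable over $\F_r$ only if it is self-dual. By
Lemma~\ref{occur}(3), $S$ is unitary if and only if some composition factor of
$\ad\otimes_{\F_r}\ad$ is not absolutely irreducible.

\smallskip
\emph{Symplectic and orthogonal groups.} Here $K_M=\F_r$. The group is orthogonal
if $\delta$ has the form $\binom m2$, and otherwise it is symplectic with
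$\delta=\binom m2-1-\varepsilon$. In both cases $\delta$ determines $m$. It remains
to find the sign of an orthogonal group of even dimension.

\subsection{The sign of an orthogonal group}

Let $p$ be odd and $m$ even. Let $b$ be the symmetric form on $U$, and let
$M=\mathfrak{so}(U)\cong\Lambda^2U$, with the form $\beta_0(x,y)=\frac12\tr(xy)$.
Take an orthogonal basis $e_1,\dots,e_m$ of $U$. The elements $e_i\wedge e_j$
form an orthogonal basis of $M$, with norms $-b(e_i,e_i)b(e_j,e_j)$. So modulo
squares
\[
\det\beta_0\equiv(-1)^{\binom m2}(\det b)^{m-1}\equiv(-1)^{m/2}\det b .
\]
Thus $S$ has plus type if and only if $\det\beta_0$ is a square. We can compute a
nonzero invariant form $\beta=c\beta_0$ on $M$, and we need $c$ modulo squares.

\begin{lemma}
Every $S$-invariant $\F_r$-bilinear product on $M$ is a multiple of the Lie
bracket.
\end{lemma}

\begin{proof}
It is equivalent to show that the invariant trilinear forms $\tau$ form a space
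of dimension one. Choose the basis with $b(e_i,e_i)=1$ for $i<m$, and put
$U'=\langle e_1,\dots,e_{m-1}\rangle$. The group $\Omega(U)$ contains the even sign
changes and the even permutations of $e_1,\dots,e_{m-1}$.

By the sign changes, $\tau$ vanishes on a triple of basis elements unless each
index occurs an even number of times. So only the triples
$e_i\wedge e_j,\ e_j\wedge e_h,\ e_h\wedge e_i$ matter. By the permutations, the
restriction of $\tau$ to $\Lambda^2U'$ is determined by a single value. Finally,
Witt's lemma shows that every nondegenerate $3$-space can be moved into $U'$ by
an element of $\Omega(U)$. So that restriction determines $\tau$.
\end{proof}

Compute a nonzero invariant product $x*y=a[x,y]$. Let $\mu(x)$ be the map
$y\mapsto x*y$, and let $(x_i)$ and $(x_i')$ be bases of $M$ dual under $\beta$.
Put $C=\sum_i\mu(x_i)\otimes\mu(x_i')$, an endomorphism of $M\otimes M$.

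\begin{lemma}
The nonzero eigenvalue of $C$ of largest algebraic multiplicity is
$\theta=2a^2/c$. Hence $S$ has plus type if and only if
$(2\theta)^{\dim M}\det\beta$ is a square in $\F_r$.
\end{lemma}

\begin{proof}
We have $C=(a^2/c)C_0$, where $C_0$ is formed from the bracket and $\beta_0$.
With respect to an orthonormal basis of $U\otimes\Bbbk$, the matrix of $C_0$ is the
reduction of an integer matrix. We first find its eigenvalues in characteristic
zero.

On $U\otimes U$ the analogous operator is $s-e$, where $s$ interchanges the
factors and $e$ has rank one. On $\Lambda^2U\otimes\Lambda^2U\subseteq
U^{\otimes4}$ we therefore have $C_0=\sum(s_{ij}-e_{ij})$, summed over
$i\in\{1,2\}$ and $j\in\{3,4\}$. The sum of the $e_{ij}$ has rank at most $4m^2$.
As $s_{12}=s_{34}=-1$ on this space, the sum of the $s_{ij}$ is $2$ plus the sum of
all transpositions in $\Sym(4)$. It acts on the summands of shapes $(2,2)$,
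$(2,1,1)$ and $(1^4)$ as $2$, $0$ and $-4$.

So $C_0$ has the eigenvalues $2,0,-4$ with multiplicities $m^4/12$, $m^4/8$ and
$m^4/24$, each up to $O(m^3)$. Its other eigenvalues have total multiplicity
$O(m^2)$. Reducing the characteristic polynomial modulo $p$ proves the first
assertion, also when $p=3$. The second follows since $2\theta\equiv c$ modulo
squares.
\end{proof}

\subsection{Groups of bounded rank}

Now let $\delta\le\delta_0$. The square of the dimension of any nontrivial
irreducible $\bS$-module exceeds $\dim\bS\ge\delta$. So $M$ has a single Steinberg
factor. For a suitable embedding of $K_M$ in $\Bbbk$, it becomes $L(\lambda)$ with
$\lambda$ restricted. The rank of $\bS$ is bounded, and restriction to root
subgroups $\SL_2$ shows that the coefficients of $\lambda$ are less than
$\delta_0$. Hence $(\bS,\lambda)$ belongs to a finite list of types and weights
that does not depend on $p$.

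Let $\Sigma_j$ be the set of composition factors of the $\bS$-module
$(L(\lambda)\otimes L(\lambda)^*)^{\otimes j}$, up to isomorphism. These sets
increase with $j$. Let $P_j$ be the multiset of dimensions of the members of
$\Sigma_j$. We use the same notation in characteristic zero.

\begin{lemma}\label{profile}
In a fixed characteristic, the sequence $P_1,P_2,\dots$ determines the Dynkin
type of $\bS$. The union of the $\Sigma_j$ contains a Frobenius twist of each
irreducible module on which the finite centre of $\bS$ acts trivially.
\end{lemma}

\begin{proof}
Let $\bar\bS$ be the image of $\bS$ on the self-dual module
$L(\lambda)\otimes L(\lambda)^*$. The union of the $\Sigma_j$ consists of all
irreducible $\bar\bS$-modules. The map from $\bS$ modulo its finite centre to
$\bar\bS$ is a bijective isogeny, so it divides a power of the Frobenius map.
This proves the second assertion.

Let $l$ be the rank and $\nu$ the number of positive roots. The dominant weights
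of $\bar\bS$ form a finitely generated monoid, and $L(\mu+\mu')$ is a composition
factor of $L(\mu)\otimes L(\mu')$. So the highest weights in $\Sigma_j$ include all
dominant weights of norm at most a constant times $j$, and they all have norm
$O(j)$. Thus $|\Sigma_j|$ has order of growth $j^l$. By Weyl's formula
$\max P_j=O(j^\nu)$. This order is attained, by Weyl's formula in characteristic
zero, and by the Steinberg modules or their twists in characteristic $p$.

The pair $(l,\nu)$ determines the type, except that it does not separate $B_l$
from $C_l$, or $E_6$ from $B_6$ and $C_6$. For $p\ne2$ and $l\ge3$, the dimension
$2l+1$ occurs for $B_l$ and for neither of the others. One of the dimensions
$64,65$ occurs for $C_6$, and neither occurs for $E_6$; see \cite{Lub}. For $p=2$
we have identified $B_l$ with $C_l$.
\end{proof}

In each characteristic we can therefore choose $j$ with the following
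properties, for all pairs on our finite list.
\begin{itemize}[itemsep=0pt]
\item $P_1,\dots,P_j$ determine the type.
\item $\Sigma_j$ contains twists of the modules whose highest weights are the
highest long root and the highest short root.
\item $\Sigma_j$ contains a module moved by every nontrivial graph automorphism.
\end{itemize}
The value of $j$ chosen in characteristic zero works for all large $p$, because
Weyl modules of bounded highest weight are then irreducible. Only finitely many
primes remain. So $j$ is bounded, and a single finite table converts
$p,P_1,\dots,P_j$ into the type. We take $k\ge4j$.

Now choose $B_0$ so that the field size $r$ of $S$ is large compared with all the
weights in $\Sigma_j$. By Steinberg's theorems, the members of $\Sigma_j$ are then
irreducible and pairwise nonisomorphic on $S$. We can thus compute
$P_1,\dots,P_j$ from the tensor powers of $M\otimes M^*$ over $K_M$. An
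irreducible whose endomorphism field has degree $e$ over $K_M$ accounts for $e$
members. This gives the type of $\bS$.

Suppose $S$ is not a Suzuki or Ree group, and let $e\in\{1,2,3\}$ be the order of
the graph automorphism $\tau$ that defines it. The Frobenius map cyclically
shifts the Steinberg factors of a module, applying $\tau$ after a full turn. For
a nontrivial $L(\mu)\in\Sigma_j$ either $\mu$ is restricted, or its factors occupy
less than half of the cycle. So the field of definition of $L(\mu)$ is $\F_r$ if
$\tau\mu=\mu$, and $\F_{r^e}$ otherwise. The smallest and the largest of these
fields give $r$ and $e$.

Suzuki and Ree groups arise only in types $C_2$ and $F_4$ with $p=2$, and in type
$G_2$ with $p=3$. In these cases the fields of definition again equal $\F_r$. The
nontrivial modules of least dimension are the Frobenius twists of two modules,
and both families meet $\Sigma_j$. The two are Galois conjugate on $S$ exactly
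when $S$ is a Suzuki or Ree group. We test this by comparing them as
$\F_pS$-modules. The proof of Theorem~\ref{name} is complete. \qed

\section{Combining the algorithms}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(H_i,\rho_i)$ be the leaves. At a Lie leaf put $H_i^*=H_i$. At any other
leaf, let $H_i^*\le H_i$ be a point stabiliser in the action returned by
\Alg{SmallAction}. Each $H_i^*$ has index $d^{O(\log d)}$ and a membership test.
So we can construct the action $\pi$ of $G$ on the cosets of all the $H_i^*$. By
\ref{A2} we obtain the composition factors of $\pi(G)$, and normal generators for
$G_0=\ker\pi$.

For each Lie leaf and each coset representative $g$ of $H_i$, consider the map
$x\mapsto\rho_i(gxg^{-1})$ on $G_0$. Call these maps $\sigma_1,\sigma_2,\dots$.
The group $G_0$ lies in the kernel at every other leaf. So the $\sigma_j$ have
soluble common kernel, by Theorem~\ref{reduce}(2).

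Each $\sigma_j(G_0)$ is a normal subgroup of an almost simple group. Put
$N=G_0^{(3)}$. Then $\sigma_j(N)$ is trivial or is the socle of that group. The
image of $N$ under all the $\sigma_j$ together is a subdirect product of simple
groups. It is therefore a direct product $S_1\times\dots\times S_t$, and each
nontrivial $\sigma_j|_N$ factors through exactly one $S_i$. The nonabelian
composition factors of $G$ are those of $\pi(G)$ together with $S_1,\dots,S_t$.

Let $W_j$ be the module $\F_p\oplus A$ belonging to $\sigma_j$, and let
$W=\bigoplus_jW_j$. As a sum of induced modules, $W$ is a self-dual $G$-module of
dimension $d^{O(\log d)}L^{O(1)}$. By Remark~\ref{span} we find a set which spans
$G_0$ on $W^{\otimes8k}$. Three applications of Lemma~\ref{comm} give a set which
spans $N$ on $W^{\otimes k}$.

Discard the $W_j$ on which $N$ acts trivially. If two of the others belong to the
same factor $S_i$, then both have the composition factor $\ad(S_i)$, by
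Lemma~\ref{adj}. If they belong to different factors, they have no nontrivial
composition factor in common. So we can select one $W_j$ for each $S_i$, and
Theorem~\ref{name} gives the names.

Every step takes time $2^{O(\log^4L)}$. We apply \ref{A1} only to modules of
dimension $L^{O(1)}$, which bounds the degrees of the polynomials to be factored.
\end{proof}

\section{Special linear groups in polynomial time}

Let $d\ge2$, $K=\F_q$, $A=\End_K(K^d)$ and $W=\F_p\oplus A$.

\begin{theorem}\label{crit}
There are constants $k$ and $c_0$ with the following property. If $q^d>c_0$, then
a group $G\le\GL(d,q)$ contains $\SL(d,q)$ if and only if
\[
\Env(\SL(d,q),W^{\otimes8k})\subseteq\Env(G,W^{\otimes8k}).
\]
\end{theorem}

\begin{proof}
Necessity is clear, so assume the inclusion. Let $\Gamma$ be the image of $G$ in
$\PGL(d,q)$, and put $\Omega=\PSL(d,q)$. As $\SL(d,q)$ is perfect, it suffices to
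show that $\Gamma\ge\Omega$. By Lemma~\ref{comm},
\begin{equation}\label{dense}
\Env(\Omega,W^{\otimes k})\subseteq\Env(\Gamma^{(3)},W^{\otimes k}).
\end{equation}
In particular, every $\Gamma$-invariant subspace of $W^{\otimes k}$ or of $A$ is
$\Omega$-invariant.

The only $\Omega$-invariant $K$-subspaces of $A$ are $0$, $K$, $\mathfrak{sl}_d$
and $A$. The only nontrivial composition factor is
$\mathfrak p=\mathfrak{sl}_d/(\mathfrak{sl}_d\cap K)$, which has field $K$ and
degree at least $d^2-2$.

The matrices with image in a given proper nonzero subspace of $K^d$ do not form
one of these four spaces, so $\Gamma$ is irreducible. Nor is any of the four a
proper subalgebra, so a minimal normal subgroup $N$ of $\Gamma$ has $A^N=K$. In
case (b) of Lemma~\ref{struct} with $t\ge2$, we have $d=u^t$ for some $u\ge2$. The
invariant space $\sum A_i$ would have dimension $1+t(u^2-1)$, strictly between $1$
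and $d^2-1$. Hence $N$ is abelian of order at most $d^2$, or $\Gamma$ is almost
simple with absolutely irreducible socle $N$.

\smallskip
\emph{Case 1: $N$ is not a large group of Lie type in characteristic $p$.} Here
``large'' means large enough for Lemma~\ref{adj}. By Theorem~\ref{tri}, using a
$3$-cycle in the alternating case, some nontrivial element of $N$ has $d^{O(1)}$
conjugates in $\Gamma$. Let $x$ be a matrix representing it. At most $d$ scalar
multiples of a matrix have the same determinant. So $x$ has at most $d^{c}$
conjugates under $\Gamma$, for an absolute integer constant $c$.

The tensors $(1,x^g)^{\otimes k}$ with $g\in\Gamma$ span a space of dimension at
most $d^c$. This space is $\Omega$-invariant. Dually, the $\F_p$-valued polynomials
of degree at most $k$ in the $\F_p$-coordinates of $A$ induce a space of functions
on the orbit $x^\Omega$ of dimension at most $d^c$.

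Choose $v$ with $w=vx\notin\langle v\rangle$, and a hyperplane $V_0$ containing $v$
but not $w$. The transvections with axis $V_0$ fix $v$ and move $w$ to any point of
$w+V_0$. So the linear map $y\mapsto vy$ sends $x^\Omega$ onto a set containing
$w+V_0$. For $k>c$, the polynomial functions of degree at most $k$ on $w+V_0$ span
a space of dimension at least $\binom{d-1}{c+1}$. This dimension is also at least
$\min\{q,k+1\}$, since it increases strictly with $k$ until all functions are
obtained.

The first bound shows that $d\le d_0$ for a constant $d_0$. Take $k\ge d_0^c$ with
$k>c$. The second bound then gives $q\le d_0^c$. So this case is excluded by the
choice of $c_0$.

\smallskip
\emph{Case 2: $N=S$ is a large group of Lie type in characteristic $p$.} Then
$S=\Gamma^{(3)}$. By \eqref{dense}, $\mathfrak p$ is an irreducible $\F_pS$-module
with field $K$, and it is the only nontrivial composition factor of $A$.
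Lemma~\ref{adj} gives $\mathfrak p\cong\ad(S)$, so $\dim\bS\ge d^2-2$.

The image of $\bS$ in $\SL_d(\Bbbk)$ is a simple subgroup of codimension at most
one, so it is the whole group. Thus $S$ is $\PSL(d,r)$ or $\PSU(d,r)$ for some $r$.
The field of $\ad(S)$ is $\F_r$, so $r=q$. Being perfect, $S$ lies in $\Omega$, and
comparing orders shows that it contains a Sylow $p$-subgroup of $\Omega$. By Tits'
lemma, a proper subgroup of $\Omega$ with this property lies in a proper parabolic
subgroup. Since $S$ is irreducible, $S=\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{neub}]
The case $d=1$ is trivial, and if $q^d\le c_0$ we list $G$. Otherwise we compute a
basis of the algebra $\Env(G,W^{\otimes8k})$, as in Remark~\ref{span}. The group
$\SL(d,q)$ is generated by the elementary matrices $E_{i,j}(\omega)$, with
$\omega$ in an $\F_p$-basis of $\F_q$. We test whether their images lie in this
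algebra, and apply Theorem~\ref{crit}. All of this is linear algebra over $\F_p$
in dimension $(d\log q)^{O(1)}$.
\end{proof}

\section{Complexity and limitations}

These are theoretical results. The tensor powers are large, and \Alg{Name} uses a
finite table whose existence we prove but which we have not computed. We do not
propose the algorithms as practical replacements for those of \cite{NP,HNPR}.

We have not reached polynomial time in Theorem~\ref{main}. The superpolynomial
costs come from the indices of the subgroups in \Alg{Reduce} and from the two
searches in \Alg{SmallAction}. We also do not compute the abelian composition
factors. In particular we do not obtain the order of $G$ modulo its soluble
radical, which is the quantity considered in \cite{BBS}. Finally, it remains open
whether standard generators of $\SL(d,q)$ can be expressed as straight-line
programs in $X$ in deterministic polynomial time.

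\end{document}
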